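\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\cL{{\mathcal L}}
\def\cC{{\mathcal C}}
\def\fS{{\mathfrak S}}
\def\fJ{{\mathfrak J}}
\def\tr{{\rm tr}}
\def\eps{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf Step #1.}\ }

\begin{document}

\title[Integer matrices with a given permanent]{On the number of integer matrices with a given permanent}
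\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge3$ and let $t$ be an integer. We prove that the number of $n\times n$ integer matrices with entries in $[-H,H]$ and permanent $t$ is asymptotic to $c_n(t)H^{n^2-n}$, where $c_n(t)>0$. The constant is the Hardy--Littlewood product of local densities, increased when $t=0$ by the contribution of the matrices with a zero row or column. This is the analogue for the permanent of the theorems of Duke--Rudnick--Sarnak and of Katznelson on the determinant. As applications, we count rational points on the permanental hypersurface and obtain a negative answer to a P\'olya problem over the integers.
\end{abstract}

\maketitle

\section{Introduction}

Let $A=(a_{ij})$ be an $n\times n$ matrix with integer entries, and let $|A|=\max|a_{ij}|$. The permanent and the determinant
$$\per A=\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i\sigma(i)},\qquad
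\det A=\sum_{\sigma\in S_n}{\rm sgn}(\sigma)\prod_{i=1}^n a_{i\sigma(i)}$$
are forms of degree $n$ in $n^2$ variables. One therefore expects each of them to take a prescribed value at roughly $H^{n^2-n}$ matrices with $|A|\le H$.

For the determinant the answer has been known since 1993. Counting in Euclidean balls, Duke, Rudnick and Sarnak~\cite{DRS} found an asymptotic formula of order $H^{n^2-n}$ for each nonzero value, and Katznelson~\cite{Kat} found one of order $H^{n^2-n}\log H$ for the value zero. Both proofs depend on the invariance of the determinant under $SL_n$. The permanent has no comparable symmetry when $n\ge3$, and we know of no such $n$ for which either of the following problems has been solved.

\begin{problem}\label{pr:order}
What is the order of growth of the number of integer matrices with $|A|\le H$ and $\per A=0$?
\end{problem}

\begin{problem}\label{pr:asymp}
Does the number of solutions of $\per A=t$ obey the Hardy--Littlewood asymptotic formula, once the matrices with a zero row or column are discarded?
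\end{problem}

Concerning Problem~\ref{pr:order}, the matrices with a zero row give the lower bound $H^{n^2-n}$, and Salberger's dimension growth theorem~\cite{Sal} gives the upper bound $H^{n^2-2+\eps}$. In the opposite regime, where $H$ is fixed and $n$ grows, Hunter, Kwan and Sauermann~\cite{HKS1} proved that the proportion of solutions is exponentially small.

For $t=0$, Problem~\ref{pr:asymp} is the question of Manin type~\cite{FMT} for the permanental hypersurface. Birch's theorem~\cite{Bir} would apply if the singular locus had codimension greater than $(n-1)2^n$, but this codimension is at most $2n$. Multilinear equations in so few variables have been treated when they have additional structure; see Blomer and Br\"udern~\cite{BB} for diagonal equations, and Browning, Sawin and Wang~\cite{BSW} and Luo, Song and Zeng~\cite{LSZ} for commuting matrices.

Much more is known over finite fields. Dolinar, Guterman, Kuzma and Orel~\cite{DGKO} expanded the permanent twice, obtaining a bilinear form whose coefficients are smaller permanents. They sorted the matrices by the rank of this form, estimated the lowest ranks separately, and bounded the others recursively. In this way they showed that the permanent has fewer zeros than the determinant over large fields of odd order. Budrevich and Guterman~\cite{BG} removed the restriction on the size of the field. Following~\cite{HKS2}, Sun, Yang and Zeng~\cite{SYZ} proved that the permanent becomes uniformly distributed as $n\to\infty$. Mohammadi, Ostafe and Shparlinski~\cite{MOS} counted zeros modulo a prime in boxes.

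In this paper we solve Problems~\ref{pr:order} and~\ref{pr:asymp} for every $n\ge3$. We carry the plan of~\cite{DGKO} over to the integers, with a recursion in the size of the box in place of a recursion in $n$. Three other ideas are borrowed. The comparison of large and small boxes goes back to Davenport's shrinking lemma~\cite{Dav}. Large common divisors are treated by a form of Ekedahl's sieve~\cite{Eke}. The remaining average is evaluated by combining Ratner's theory with an estimate in the cusp, as in the work of Eskin, Margulis and Mozes~\cite{EMM} and of Marklof~\cite{Mar} on quadratic forms.

The main result is stated in Section~\ref{sec:statement}. Section~\ref{sec:geometry} bounds the dimensions of the loci where the bilinear form has small rank. Section~\ref{sec:heights} sets up the recursion and shows that the maximal subpermanents are rarely small or highly divisible. Problem~\ref{pr:order} is solved in Section~\ref{sec:upper}. Section~\ref{sec:lattices} deals with the forms of full rank, and the proof is completed in Section~\ref{sec:proof}. The last two sections contain applications and examples.

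\section{Preliminaries and statement of the main result}\label{sec:statement}

Throughout, $n\ge3$ is fixed, $H\ge1$ is real, and
$$D=n(n-1).$$
We write $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the Euclidean norm, and $e(\alpha)=e^{2\pi i\alpha}$. The set of integer $k\times n$ matrices of norm at most $H$ is denoted by $M_k(H)$. A {\em per-minor} is the permanent of a square submatrix, and a {\em line} is a row or a column. Constants in $O(\cdot)$ and $\ll$ may depend on $n$ and on an arbitrarily small $\eps>0$. The symbol $o(\cdot)$ refers to $H\to\infty$ with all other parameters fixed.

Let $x,y$ be the first two rows of $A$. Let $B$ consist of the last $n-1$ rows of $A$, and $C$ of the last $n-2$ rows. Denote by $g=g(B)$ the vector whose $j$-th coordinate is the permanent of $B$ with column $j$ deleted. Denote by $Q=Q(C)$ the symmetric $n\times n$ matrix with zero diagonal whose $(i,j)$ entry, for $i\ne j$, is the permanent of $C$ with columns $i,j$ deleted. This matrix is also used in~\cite{BCMV,HKS2}. Regarding $x,y$ as column vectors, we obtain from the Laplace expansion
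\begin{equation}\label{eq:laplace}
\per A=x\cdot g(B)=x^{\tr}Q(C)y,\qquad g(B)=Q(C)y.
\end{equation}
Note that $B$ has $D$ entries and $C$ has $D-n$ entries. We call $B$ {\em regular} if $g(B)$ has at least two nonzero coordinates. The {\em height} of a nonzero integer vector is $\hgt(g)=|g|/\gcd(g)$.

Let $P_n(t;H)$ be the number of $A\in M_n(H)$ with $\per A=t$, and let $P_n^*(t;H)$ be the number of those which have no zero line. Let $\varrho(q)$ be the proportion of the matrices $B$ modulo $q$ with $g(B)\equiv0\pmod q$. The singular series and the singular integral of our equation can be written as
\begin{align*}
\fS_n(t)&=\sum_{q=1}^\infty\varrho(q)\sum_{\substack{a\bmod q\\(a,q)=1}}e(-at/q),\\
\fJ_n&=\int_{[-1,1]^D}\frac{{\rm vol}_{n-1}\bigl(g(B)^\perp\cap[-1,1]^n\bigr)}{\|g(B)\|}\,dB .
\end{align*}

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $t\in\ZZ$. Then $\fS_n(t)$ and $\fJ_n$ converge absolutely and are positive, and
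$$P_n^*(t;H)=\bigl(\fS_n(t)\fJ_n+o(1)\bigr)H^{n^2-n}.$$
Consequently $P_n(t;H)\sim c_n(t)H^{n^2-n}$, where
$$c_n(t)=\fS_n(t)\fJ_n\quad(t\ne0),\qquad c_n(0)=\fS_n(0)\fJ_n+2n\cdot2^{n^2-n}.$$
Moreover, $P_n(t;H)\ll H^{n^2-n}$ uniformly in $t$.
\end{theorem}

\begin{corollary}\label{cor:polya}
Let $n\ge3$ and $c>0$. No surjective map $\Phi$ of the set of integer $n\times n$ matrices onto itself satisfies both $\per A=\det\Phi(A)$ and $|A|\le c|\Phi(A)|$ for all $A$.
\end{corollary}

Here is the idea of the proof. With the other rows fixed, a row of a zero of the permanent normally lies in a lattice of rank $n-1$. Shrinking all $n$ rows by a factor $K$ therefore costs $K^D$, exactly the expected amount. One power of $K$ is saved when the solutions $x$ do not span $g^\perp$. When they do span it, there are $O(H^{n-1}/\hgt(g))$ of them, and we show that this quantity is bounded on average. The resulting recursion gives the order of growth. It also controls the minor arcs of the circle method well enough for them to be evaluated by equidistribution.

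We shall use two facts on integer points of norm at most $H$. A constructible set of dimension $d$ contains $O(H^d)$ of them, with a constant depending only on the number of variables and on the number and degrees of the defining polynomials. A fixed irreducible variety of dimension $d$ over $\overline\QQ$ which is not an affine subspace contains $o(H^d)$ of them. The second fact follows from Pila's bound $O(H^{d-1/2+\eps})$~\cite{Pil} if the variety is defined over $\QQ$, and by intersecting it with a Galois conjugate otherwise.

\section{Zero per-minors over $\CC$}\label{sec:geometry}

Let $Z_{k,N}$ be the variety of complex $k\times N$ matrices all of whose per-minors of order $k$ vanish. The first assertion below is a theorem of Xie~\cite{Xie}, which settled a conjecture from~\cite{BCMV}. We give a proof because we also need the second assertion.

\begin{lemma}\label{lem:codim}
If $1\le k<N$, then $Z_{k,N}$ has codimension at least $N$. If $k\ge2$ and the first row is a fixed vector $x\ne0$, then the remaining rows are confined to a variety of codimension at least $N-1$, and of codimension at least $N$ if $x$ has no zero coordinate.
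\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=1$ being clear. For $k\ge2$ the second assertion implies the first, as one sees by sorting $x$ according to its support.

Identify rows with linear forms in the commutative algebra
$$\CC[e_1,\dots,e_N]/(e_1^2,\dots,e_N^2).$$
The coefficients of a product of rows are their maximal per-minors. We may assume that $x=e_1+u$, and that the other rows are $c_ie_1+x_i$ for $2\le i\le k$, where $u$ and the $x_i$ do not involve $e_1$. The product of these other rows is $F+e_1G$, where
$$F=\prod_ix_i,\qquad G=\sum_ic_iG_i,\qquad G_i=\prod_{j\ne i}x_j .$$
For $\tau\in\CC$ let $V_\tau$ be the cone given by $F+\tau uG=0$ and $u^2G=0$. Since $x(F+e_1G)=uF+e_1(F+uG)$, the variety in question is $V_1$. Rescaling the $c_i$ shows that $V_\tau\cong V_1$ for $\tau\ne0$. Hence $\dim V_1\le\dim V_0$, by semicontinuity of the fibre dimension at the vertex. Now $V_0\subseteq Z_{k-1,N-1}\times\CC^{k-1}$, so $V_0$ has codimension at least $N-1$.

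Suppose that $x$ has no zero coordinate and that $V_0$ has a component of codimension $N-1$. This component equals $Z\times\CC^{k-1}$, where $Z$ is a component of $Z_{k-1,N-1}$ of codimension $N-1$. Thus $u^2G_i=0$ on $Z$ for each $i$. The group of column scalings is connected, so it preserves $Z$. It follows that $v^2G_i=0$ on $Z$ for a dense set of linear forms $v$ in $e_2,\dots,e_N$, and hence for all of them. Taking $v=e_a+e_b$ gives $e_ae_bG_i=0$ for all distinct $a,b\ge2$. As $G_i$ has degree $k-2\le N-3$, we conclude that $G_i=0$ on $Z$.

For $k=2$ this is absurd, since $G_i=1$. For $k\ge3$ the variety $G_i=0$ has codimension at least $N-1$ by induction, so $Z$ is one of its components. Therefore $Z$ is stable under arbitrary changes of the row $x_i$. This holds for every $i$, so $Z$ is the whole space, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ranks}
The set $Y_r=\{C:\rk Q(C)=r\}$ has codimension at least $n-r$, and $Y_1$ is empty. If $v\in\CC^n$ has at least two nonzero coordinates, then $\{C\in Y_2:v\in\im Q(C)\}$ has codimension at least $n-1$.
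\end{lemma}

\begin{proof}
The pairs $(y,C)$ with $C\in Y_r$ and $Q(C)y=0$ lie in $Z_{n-1,n}$. So $\dim Y_r+n-r\le D-n$, which is the first claim. A symmetric matrix of rank one has a nonzero diagonal entry, so $Y_1$ is empty.

If the last claim fails, the set in question contains a component $Y$ of $Y_2$ of codimension $n-2$. For an invertible diagonal matrix $\Delta$ we have
$$Q(C\Delta)=(\det\Delta)\,\Delta^{-1}Q(C)\Delta^{-1}.$$
Thus $Y$ is stable under column scalings, and for $C\in Y$ the image of $Q(C)$ contains every $\Delta v$. This image is therefore spanned by two coordinate vectors. Since $n\ge3$, the matrix $Q(C)$ has a zero row, that is, deleting some column of $C$ gives an element of $Z_{n-2,n-1}$. By Lemma~\ref{lem:codim}, $Y$ has codimension at least $n-1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:irregular}
{\rm(a)} There are $O(H^{D-n})$ matrices $B\in M_{n-1}(H)$ with $g(B)=0$, and only $o(H^{D-n})$ of them have no zero row.

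{\rm(b)} There are $O(H^{D-n+1})$ matrices $B\in M_{n-1}(H)$ with $g(B)\in\ZZ e_j$, and only $o(H^{D-n+1})$ of them have a nonzero $j$-th column.
\end{lemma}

\begin{proof}
The cone $g=0$ has codimension at least $n$. It is cut out of the cone $g\in\CC e_j$ by one equation, so the latter has codimension at least $n-1$. This gives the $O$-bounds.

For the $o$-bounds it suffices to find the linear components $U$ of codimension $n$ in case (a), and of codimension $n-1$ in case (b). Such a component is stable under row and column scalings, so it is a coordinate subspace. Adjoin a first row $x$, arbitrary in case (a) and subject to $x_j=0$ in case (b). We obtain a set of exactly $n$ positions whose vanishing forces $\per A=0$. By the Frobenius--K\"onig theorem it contains an $a\times b$ block with $a+b=n+1$. Since $ab\le n$, the set is a line. It must be a row of $B$ in case (a), and the $j$-th column in case (b).
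\end{proof}

\section{Per-minors of small height over $\ZZ$}\label{sec:heights}

We begin with a standard packing estimate.

\begin{lemma}\label{lem:packing}
Let $\Lambda$ be a lattice and $\Omega$ a compact convex set with $\Omega=-\Omega$. If $\Lambda\cap\Omega$ spans a space of dimension at most $r$, then for $K\ge1$
$$\#(\Lambda\cap\Omega)\le(3K)^r\,\#(\Lambda\cap K^{-1}\Omega).$$
\end{lemma}

\begin{proof}
The set $\Omega$ defines a norm on the span. Choose a maximal subset of $\Lambda\cap\Omega$ with mutual distances greater than $1/K$. By comparing volumes, it has at most $(2K+1)^r$ elements. Each point of $\Lambda\cap\Omega$ differs from one of them by a point of $\Lambda\cap K^{-1}\Omega$.
\end{proof}

The next lemma is our recursion. The linear systems of small rank are set aside, and all the others are treated alike.

\begin{lemma}\label{lem:recursion}
Let $F:(\ZZ^n)^k\to\ZZ^s$ be multilinear, and let $N(H)$ count its zeros of norm at most $H$. Let $E(H)$ count those zeros at which, for some $i$, the linear map obtained by fixing all arguments except the $i$-th has a kernel of rank greater than $r$. Then for $K\ge1$
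\begin{equation}\label{eq:rec}
N(H)\le(3K)^{kr}\bigl(N(H/K)+kE(H)\bigr),
\end{equation}
and for $1\le X\le H$
\begin{equation}\label{eq:rec2}
N(H)\ll(H/X)^{kr+1/2}N(X)+\sup_{X\le h\le H}(H/h)^{kr+1/2}E(h),
\end{equation}
with a constant depending only on $k$ and $r$.
\end{lemma}

\begin{proof}
Reduce the bounds on the $k$ arguments from $H$ to $H/K$ one at a time. At each stage discard at most $E(H)$ zeros, and apply Lemma~\ref{lem:packing} to the remaining kernels. This proves~\eqref{eq:rec}. Now take $K\ge2$ with $3^{kr}\le K^{1/4}$, iterate until $H/K^j\le X$, and sum a geometric series to obtain~\eqref{eq:rec2}.
\end{proof}

\begin{lemma}\label{lem:direction}
If $v\in\ZZ^n$ has at least two nonzero coordinates, then there are $O(H^{D-n})$ matrices $B\in M_{n-1}(H)$ with $g(B)\in\QQ v$, uniformly in $v$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:recursion} to $F(B)=g(B)\wedge v$, with $k=n-1$ and $r=n-2$. The map is symmetric in the rows, and the kernel in the row $y$ is $\{y:Qy\in\QQ v\}$. Its rank exceeds $n-2$ only if $Q=0$, when it is $n$, or if $\rk Q=2$ and $v\in\im Q$, when it is $n-1$. Hence $E(h)\ll h^{D-n}$ by Lemma~\ref{lem:ranks}. Since $kr+1/2<n(n-2)=D-n$, the claim follows from~\eqref{eq:rec2} with $X=1$.
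\end{proof}

Put $\eta=1/(2D-2)$.

\begin{lemma}\label{lem:height}
For $M\ge1$ the number of regular $B\in M_{n-1}(H)$ with $\hgt(g(B))\le H^{n-1}/M$ is $O(M^{-1-\eta}H^D)$.
\end{lemma}

\begin{proof}
By the {\em density} of a subset of $M_{n-1}(H)$ we mean its cardinality divided by $H^D$. Let $T(H,M)$ be the density of the set of $B$ with $g\ne0$ and $\hgt(g)\le H^{n-1}/M$. Let $T^*(H,M)$ be the density of its regular part.

\step1 We sum Lemma~\ref{lem:direction} over the primitive vectors $v$ with $|v|\le H^{n-1}/M$, and use Lemma~\ref{lem:irregular}(b) for the coordinate vectors. This gives
\begin{equation}\label{eq:base}
T^*(H,M)\ll H^{D-n}M^{-n},\qquad T(H,M)\ll H^{D-n}M^{-n}+H^{1-n}.
\end{equation}

\step2 Let $1\le h\le H$, and let $\mathcal Q$ be a finite set of positive integers. We claim that the matrices with $\gcd(g)\in\mathcal Q$ contribute
\begin{equation}\label{eq:shrink}
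\ll(\#\mathcal Q)\,h^{-n}+h^\eps\,T(h,M)
\end{equation}
to $T(H,M)$. Indeed, such a matrix satisfies $q\mid g$ and $|g|\le qH^{n-1}/M$ for some $q\in\mathcal Q$. Fix $q$. For each single row these conditions define a lattice and a symmetric convex set. Applying Lemma~\ref{lem:packing} to the $n-1$ rows in turn, with $K=H/h$ and $r=n$, we bound the number of matrices by a constant times
$$(H/h)^D\,\#\{B\in M_{n-1}(h):\ q\mid g,\ |g|\le qh^{n-1}/M\}.$$
For each $q$, the last set contains $O(h^{D-n})$ matrices with $g=0$. Every other matrix in it has $\hgt(g)\le h^{n-1}/M$, and occurs for $O(h^\eps)$ values of $q$ by the divisor bound. This proves~\eqref{eq:shrink}.

\step3 Let $\rad(q)$ be the product of the primes dividing $q$. We claim that for $1\le h\le H$ the matrices with $g\ne0$ and $\rad(\gcd(g))>h$ have density $O(H^\eps h^{1-n})$.

By Lemma~\ref{lem:codim} and Noether normalization, there are $D$ independent integer linear forms $(z',z_1,\dots,z_n)$ in the entries of $B$ such that $\QQ[B]/(g_1,\dots,g_n)$ is finite over $\QQ[z']$. Here $z'$ consists of $D-n$ forms. So for each $i$ the ideal $(g_1,\dots,g_n)$ of $\ZZ[B]$ contains an integer polynomial $f_i(z',z_i)$ whose leading coefficient in $z_i$ is a nonzero constant.

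All the $f_i$ vanish at only $O(H^{D-n})$ matrices. Suppose then that, say, $f_1\ne0$ at $B$. There are $O(H^{D-n+1})$ choices of $(z',z_1)$. The squarefree number $r=\rad(\gcd(g))$ divides $f_1(z',z_1)$, which leaves $O(H^\eps)$ choices for it. For $i\ge2$ the congruence $f_i(z',z_i)\equiv0\pmod r$ has $O(r^\eps)$ roots. As $r>h$, this leaves $O(H^{1+\eps}/h)$ choices of $z_i$. The claim follows.

\step4 Put $\kappa=n-1-1/n$, so that $(n-1)/\kappa=1+2\eta$. Suppose first that $M\le H^\kappa$, and take $h=M^{1/\kappa}$. Then $T(h,M)\ll h^{1-n}$ by~\eqref{eq:base}. Let $\mathcal Q$ be the set of $q\le(n-1)!\,H^{n-1}$ with $\rad(q)\le h$. The number of $q\le Y$ with a given radical $r$ is at most
$$Y^\eps\prod_{p\mid r}(p^\eps-1)^{-1}\ll Y^\eps,$$
so $\#\mathcal Q\ll H^\eps h$. Steps 2 and 3 now give
\begin{equation}\label{eq:lossy}
T(H,M)\ll H^\eps h^{1-n}=H^\eps M^{-1-2\eta}\qquad(M\le H^\kappa).
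\end{equation}
If $M>H^\kappa$, then~\eqref{eq:base} directly gives $T^*(H,M)\ll M^{-1-2\eta}$. So the lemma holds whenever $H\le M^2$.

\step5 Let $H>M^2$. The matrices with
$$H^{n-1}/(2M)<\hgt(g)\le H^{n-1}/M$$
have $\gcd(g)\ll M$. By~\eqref{eq:shrink} with $h=M^2$, and then by~\eqref{eq:lossy}, their density is
$$\ll M^{1-2n}+M^\eps\,T(M^2,M)\ll M^{-1-\eta}.$$
Thus $T^*(H,M)-T^*(H,2M)\ll M^{-1-\eta}$ for all $H,M\ge1$. It remains to sum this over $M,2M,4M,\dots$.
\end{proof}

\begin{corollary}\label{cor:height}
For $M\ge1$ we have, with $B$ running over $M_{n-1}(H)$,
\begin{align}
\sum_{\substack{B\ {\rm regular}\\ \hgt(g)\le H^{n-1}/M}}\frac{H^{n-1}}{\hgt(g)}&\ll M^{-\eta}H^D,\label{eq:tail}\\
\sum_{g(B)\ne0}\frac{H^{n-1}}{\hgt(g)}&\ll H^D.\label{eq:mean}
\end{align}
\end{corollary}

\begin{proof}
The first bound follows from Lemma~\ref{lem:height} by dyadic summation. For the second, take $M=1$, note that the other regular matrices contribute at most $1$ each, and use Lemma~\ref{lem:irregular}(b).
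\end{proof}

\section{Upper bounds}\label{sec:upper}

Let $W(B;H)$ be the number of $x\in\ZZ^n$ with $|x|\le H$ and $x\cdot g(B)=0$. By subtracting one fixed solution, we see that for every $t$
\begin{equation}\label{eq:inhom}
\#\{x:|x|\le H,\ x\cdot g(B)=t\}\le W(B;2H)\ll W(B;H).
\end{equation}
Suppose that $g\ne0$. The lattice $\ZZ^n\cap g^\perp$ has covolume $\|g\|/\gcd(g)\ge\hgt(g)$. If its vectors of norm at most $H$ span $g^\perp$, then its Voronoi cell has diameter $O(H)$, and so $W(B;H)\ll H^{n-1}/\hgt(g)$. Otherwise Lemma~\ref{lem:packing} applies with $r=n-2$. In both cases, for $K\ge1$,
\begin{equation}\label{eq:dich}
W(B;H)\le O\Bigl(\frac{H^{n-1}}{\hgt(g)}\Bigr)+(3K)^{n-2}\,W(B;H/K).
\end{equation}

For a fixed first row $x$, let $N_x$ and $E_x$ be the counting functions of Lemma~\ref{lem:recursion} for the map $B\mapsto x\cdot g(B)$, with $k=r=n-1$. By~\eqref{eq:laplace} and the symmetry in the rows,
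\begin{equation}\label{eq:Ex}
E_x(h)\ll h^n\,\#\{C\in M_{n-2}(h):Q(C)x=0\}.
\end{equation}

\begin{lemma}\label{lem:upper}
We have $P_n(t;H)\ll H^D$, uniformly in $t$.
\end{lemma}

\begin{proof}
By~\eqref{eq:inhom} we may take $t=0$. The matrices with $g=0$ contribute $O(H^D)$ by Lemma~\ref{lem:irregular}(a). So~\eqref{eq:dich} and~\eqref{eq:mean} give
$$P_n(0;H)\le O(H^D)+(3K)^{n-2}\sum_{|x|\le H/K}N_x(H).$$
By~\eqref{eq:Ex} and Lemma~\ref{lem:irregular}(a) we have $\sum_{|x|\le H}E_x(H)\ll H^D$. Since $n-2+(n-1)^2=D-1$, inequality~\eqref{eq:rec} yields
$$P_n(0;H)\le(3K)^{D-1}P_n(0;H/K)+O_K(H^D).$$
Take $K=2\cdot3^{D-1}$. Then $p(H)=H^{-D}P_n(0;H)$ satisfies $p(H)\le\frac12p(H/K)+O(1)$. It is bounded on $[1,K]$, and hence on $[1,\infty)$.
\end{proof}

\begin{lemma}\label{lem:short}
For $K\ge1$ the number of $A\in M_n(H)$ with $\per A=0$ and $0<|x|\le H/K$ is $O(K^{3/2-n}H^D)$. The same holds with $y$ in place of $x$.
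\end{lemma}

\begin{proof}
We may assume that $X=H/K\ge1$. Let $x\ne0$. By~\eqref{eq:Ex} and Lemma~\ref{lem:codim}, $E_x(h)\ll h^{d(x)}$, where $d(x)=D-n$ if $x$ has no zero coordinate, and $d(x)=D-n+1=(n-1)^2$ otherwise. So~\eqref{eq:rec2} gives
$$N_x(H)\ll K^{(n-1)^2+1/2}\bigl(N_x(X)+X^{d(x)}\bigr).$$
There are $O(X^n)$ vectors $x$ of the first kind and $O(X^{n-1})$ of the second. By Lemma~\ref{lem:upper}, the sum over $x$ is
$$\ll K^{(n-1)^2+1/2}X^D=K^{3/2-n}H^D.$$
The last assertion follows by exchanging two rows.
\end{proof}

We can now dispose of all the bilinear forms of rank less than $n$.

\begin{lemma}\label{lem:singular}
For fixed $t$, the matrices with $\det Q(C)=0$ contribute $o(H^D)$ to $P_n^*(t;H)$.
\end{lemma}

\begin{proof}
Let $J$ be the $n\times n$ matrix of ones. If all entries of $C$ equal $1$, then $Q=(n-2)!\,(J-I)$ is invertible. So only $O(H^{D-1})$ matrices $B$ have $\det Q(C)=0$.

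By~\eqref{eq:inhom}, \eqref{eq:dich}, \eqref{eq:tail} and Lemma~\ref{lem:short}, the regular ones among them contribute
$$\ll MH^{D-1}+M^{-\eta}H^D+K^{n-2}\bigl(H^{D-1}+K^{3/2-n}H^D\bigr).$$
Since $M$ and $K$ may be arbitrarily large, this is $o(H^D)$.

The matrices with $g=0$ contribute $o(H^D)$ by Lemma~\ref{lem:irregular}(a). Finally, let $g=de_j$ with $d\ne0$. There are $O(H^{n-1})$ choices of $x$, so we have to show that there are $o(H^{D-n+1})$ choices of $B$. If the $j$-th column of $B$ is nonzero, this is Lemma~\ref{lem:irregular}(b). Otherwise $x_j\ne0$, so $t=dx_j\ne0$. The other $(n-1)^2=D-n+1$ entries of $B$ then form a matrix whose permanent $d$ divides $t$, which confines them to finitely many hypersurfaces.
\end{proof}

\section{Bilinear forms of full rank}\label{sec:lattices}

Let $\cC(H)=\{C\in M_{n-2}(H):\det Q(C)\ne0\}$. A matrix in $\cC(H)$ has no zero line, because a zero row gives $Q=0$ and a zero column gives $\rk Q\le2$.

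Put $G=\Sp_{2n}(\RR)$ and $\Gamma=\Sp_{2n}(\ZZ)$. We identify $G/\Gamma$ with the set of lattices $k\ZZ^{2n}$, $k\in G$, and denote its invariant probability measure by $\mu_G$. For a symmetric matrix $S$ put
$$u(S)=\begin{pmatrix}I&S\\0&I\end{pmatrix},\qquad a_H=\begin{pmatrix}HI&0\\0&H^{-1}I\end{pmatrix}.$$
To $C\in\cC(H)$ and $\theta\in\RR/\ZZ$ we attach the lattice
$$\cL(\theta,C)=a_Hu(\theta Q)\ZZ^{2n}=\bigl\{\bigl(H(\theta Qy+m),\,y/H\bigr):m,y\in\ZZ^n\bigr\}.$$
For $K\ge1$ let $\nu_K(\cL)$ be the number of nonzero vectors of norm at most $1/K$ in a lattice $\cL$. By Mahler's criterion the set $\{\nu_K=0\}$ is relatively compact in $G/\Gamma$.

For $R\ge(n-1)!$ let the major arcs $\mathfrak M(R)$ consist of all $\theta$ within $RH^{-n}$ of a fraction with denominator at most $R$. Let $\mathfrak m(R)$ be their complement.

\begin{lemma}\label{lem:cusp}
With a constant independent of $K$ and $R$,
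$$\limsup_{H\to\infty}\frac1{H^{D-n}}\sum_{C\in\cC(H)}\int_{\mathfrak m(R)}\nu_K(\cL(\theta,C))\,d\theta\ll K^{-n-1/2}+R^{-\eta}.$$
\end{lemma}

\begin{proof}
Let $H$ be large. A vector counted by $\nu_K$ is given by $y$ and $m$ with
\begin{equation}\label{eq:shortvec}
0<|y|\le H/K,\qquad|\theta g+m|\le(HK)^{-1},
\end{equation}
where $g=Qy=g(B)\ne0$. For given $B$ and $\theta\in[0,1)$ there is at most one $m$. We estimate the measure of the admissible $\theta$ and sum over $B$.

\step1 Consider the matrices $B$ for which~\eqref{eq:shortvec} has a solution with $m\notin\QQ g$. Put $L=\lfloor HK/(2n)\rfloor$. If $x\in\ZZ^n$, $|x|\le L$ and $x\cdot g=0$, then $|x\cdot m|\le1/2$, and so $x\cdot m=0$. These $x$ therefore span a space of dimension at most $n-2$. By Lemma~\ref{lem:packing},
$$W(B;L)\ll K^{n-2}W(B;H).$$
The Fej\'er kernel $F_L(\alpha)=\sum_{|k|<L}(1-|k|/L)e(k\alpha)$ is nonnegative, and it is $\gg L$ within $1/(2L)$ of an integer. So the set of $\theta$ satisfying~\eqref{eq:shortvec} for some $m$ has measure
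$$\ll L^{-n}\int_0^1\prod_{j=1}^nF_L(\theta g_j)\,d\theta\le L^{-n}W(B;L)\ll H^{-n}K^{-2}W(B;H).$$
By Lemma~\ref{lem:short} the sum over these $B$ is $O(K^{-n-1/2}H^{D-n})$.

\step2 In all remaining solutions $m=-ag/d$, where $d=\gcd(g)$ and $a\in\ZZ$. Then $|\theta-a/d|\le(H|g|)^{-1}$. For a given $B$, the set of such $\theta$ has measure at most $2/(H\hgt(g))$. Put $M=R/(n-1)!$. If $\hgt(g)>H^{n-1}/M$, then $d\le R$ and $(H|g|)^{-1}\le RH^{-n}$, so $\theta\in\mathfrak M(R)$. By~\eqref{eq:tail} the other regular $B$ contribute $O(R^{-\eta}H^{D-n})$. The matrices $B$ which are not regular contribute $o(H^{D-n})$ by Lemma~\ref{lem:irregular}(b), since $C$ has no zero column.
\end{proof}

We need three known facts about $G/\Gamma$. The first is Moore's theorem~\cite{Moo} that every nontrivial one-parameter unipotent subgroup acts ergodically on $(G/\Gamma,\mu_G)$. The second is Siegel's mean value formula for symplectic lattices (see~\cite{KY}). It says that for a Schwartz function $f$ on $\RR^{2n}$, the function $\tilde f(\cL)=\sum_{v\in\cL}f(v)$ is integrable and
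\begin{equation}\label{eq:siegel}
\int\tilde f\,d\mu_G=f(0)+\int_{\RR^{2n}}f(v)\,dv .
\end{equation}
The third is the following consequence of Ratner's measure classification~\cite{Rat}. It is due to Mozes and Shah~\cite[Theorem~1.1]{MS}, and the assertion on $\Gamma p$ is due to Dani and Margulis~\cite[Theorem~3.4]{DM}.

\begin{theorem}\label{thm:MS}
Let $\mu_i$ be the invariant probability measures on periodic orbits of one-parameter unipotent subgroups $U_i\subset G$. Suppose that they converge weakly to a probability measure $\mu$ on $G/\Gamma$. Then there are a closed connected subgroup $L\subseteq G$ and a convergent sequence $k_i\to k$ in $G$ such that $\mu$ is the $kLk^{-1}$-invariant probability measure on the closed orbit $kL\Gamma/\Gamma$, and for all large $i$
$${\rm supp}\,\mu_i\subseteq k_iL\Gamma/\Gamma,\qquad U_i\subseteq k_iLk_i^{-1}.$$
Moreover, let $p$ span the line $\bigwedge^{\dim L}\Lie L$ in $\bigwedge^{\dim L}\Lie G$. Then $L$ fixes $p$, and the orbit $\Gamma p$ is closed and discrete.
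\end{theorem}

Let $\delta_t=1$ if $t=0$, and $\delta_t=0$ otherwise.

\begin{lemma}\label{lem:equi}
For $t\in\ZZ$ and a continuous compactly supported function $\varphi$ on $G/\Gamma$,
$$\sum_{C\in\cC(H)}\Bigl|\int_0^1\varphi(\cL(\theta,C))\,e(-t\theta)\,d\theta-\delta_t\int\varphi\,d\mu_G\Bigr|=o(H^{D-n}).$$
\end{lemma}

\begin{proof}
Suppose not. The terms are bounded, so there are $c>0$ and arbitrarily large $H$ for which at least $cH^{D-n}$ terms exceed $c$.

\step1 We select a sequence of such terms. Let $\mu_{H,C}$ be the image of $d\theta$ under $\theta\mapsto\cL(\theta,C)$. For fixed $R$ the measure of $\mathfrak M(R)$ tends to zero. So by Lemma~\ref{lem:cusp}, for each $j\ge1$ there is $K_j$ such that for all large $H$
$$\sum_{C\in\cC(H)}\mu_{H,C}\{\nu_{K_j}>0\}\le\tfrac12\,c\,4^{-j}H^{D-n}.$$
Hence $\mu_{H,C}\{\nu_{K_j}>0\}>2^{-j}$ for at most $\frac12c\,2^{-j}H^{D-n}$ matrices $C$. Enumerate the nonzero rational polynomials in the entries of $C$; each vanishes at $o(H^{D-n})$ matrices. We can therefore choose $H_i\to\infty$ and $C_i\in\cC(H_i)$ such that the corresponding term exceeds $c$, none of the first $i$ polynomials vanishes at $C_i$, and $\mu_i=\mu_{H_i,C_i}$ satisfies
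$$\mu_i\{\nu_{K_j}>0\}\le2^{-j}\qquad(j\le i).$$
By expanding its coefficients in a basis over $\QQ$, we see that a nonzero real polynomial also vanishes at only finitely many $C_i$.

The sequence $\mu_i$ is tight, so we may assume that it converges to a probability measure $\mu$. Put $Q_i=Q(C_i)$. Since $u(Q_i)\in\Gamma$ and $a_Hu(S)=u(H^2S)a_H$, Theorem~\ref{thm:MS} applies with $U_i=u(\RR Q_i)$.

\step2 In $\Lie G$ put
$$E(S)=\begin{pmatrix}0&S\\0&0\end{pmatrix},\qquad F(S)=\begin{pmatrix}0&0\\S&0\end{pmatrix},\qquad\mathsf h=\begin{pmatrix}I&0\\0&-I\end{pmatrix}.$$
For invertible symmetric $S$, the elements $E(S),\mathsf h,F(S^{-1})$ form an $\mathfrak{sl}_2$-triple. So in any finite-dimensional representation, the kernel of $E(S)$ lies in the sum of the eigenspaces of $\mathsf h$ with nonnegative eigenvalues. Also, a vector killed by $\mathsf h$ is killed by $E(S)$ if and only if it is killed by $F(S^{-1})$.

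Since $a_{H_i}\Gamma\in{\rm supp}\,\mu_i$, there is $\gamma_i\in\Gamma$ with $a_{H_i}\gamma_i\in k_iL$. Put $p_i=\gamma_ip$. The vectors $a_{H_i}p_i=k_ip$ are bounded and fixed by $U_i$. As $a_{H_i}$ normalizes $U_i$, we get $E(Q_i)p_i=0$. The matrix $Q_i$ is invertible, so $p_i$ involves only nonnegative eigenvalues of $\mathsf h$. Since $a_H=\exp(\mathsf h\log H)$, the vectors $p_i$ are bounded too. They lie in $\Gamma p$, so along a subsequence they all equal one vector $p_0$. The boundedness of $a_{H_i}p_0$ now gives $\mathsf hp_0=0$.

\step3 We show that $L=G$. The polynomial map $C\mapsto E(Q(C))p_0$ vanishes at infinitely many $C_i$, and hence identically. Taking distinct coordinate vectors as the rows of $C$, we see that the matrices $Q(C)$ span all symmetric matrices with zero diagonal. Thus $E(S)p_0=0$ for every such $S$, and $F(S^{-1})p_0=0$ when $S$ is also invertible.

The span of these inverses is stable under $S'\mapsto\Delta S'\Delta$ for invertible diagonal $\Delta$. So it is a coordinate subspace of the space of symmetric matrices. It contains
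$$(J-I)^{-1}=\tfrac1{n-1}J-I,$$
which has no zero entry because $n\ge3$. Hence $F(S)p_0=0$ for all symmetric $S$, and then also $E(S)p_0=0$ for all symmetric $S$. These elements generate $\Lie G$, so $G$ fixes $p_0$, and therefore $p$. Thus $\Lie L$ is a nonzero ideal of the simple algebra $\Lie G$. We conclude that $L=G$ and $\mu=\mu_G$.

\step4 Let $\mu_i'$ be the image of $e(-t\theta)\,d\theta$ under $\theta\mapsto\cL(\theta,C_i)$. Then $|\mu_i'|\le\mu_i$. Along a subsequence, $\mu_i'\to\psi\mu_G$ with $\psi$ bounded and $\int\psi\,d\mu_G=\delta_t$, and $Q_i/|Q_i|\to Q_\infty\ne0$. The element $u(sQ_i/|Q_i|)$ acts on our orbit by shifting $\theta$ by $s/(H_i^2|Q_i|)$, which tends to zero. So $\psi$ is invariant under $u(\RR Q_\infty)$, and $\psi=\delta_t$ by Moore's theorem. Hence $\int\varphi\,d\mu_i'\to\delta_t\int\varphi\,d\mu_G$, contrary to the choice of the $C_i$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

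\begin{proof}[Proof of Theorem~\ref{thm:main}]
The uniform upper bound is Lemma~\ref{lem:upper}. There are $(2n+o(1))(2H)^D$ matrices with a zero line, and all have permanent zero. It remains to treat the constants and $P_n^*(t;H)$.

\step1 We first prove convergence and positivity. Let $\phi$ be Euler's function. If $B\in M_{n-1}(H)$ and $g\ne0$, then
$$\sum_{q\mid g}\phi(q)=\gcd(g)\ll\frac{H^{n-1}}{\hgt(g)},\qquad\frac1{|g(B/H)|}\le\frac{H^{n-1}}{\hgt(g)}.$$
The proportion of $B$ with $g=0$ tends to zero. Averaging over $B$, using~\eqref{eq:mean} and letting $H\to\infty$, we find that
$$\sum_{q\le R}\phi(q)\varrho(q)\ll1,\qquad\int_{[-1,1]^D}\min\{R,|g(B)|^{-1}\}\,dB\ll1,$$
uniformly in $R$. So $\fS_n(t)$ converges absolutely, $1/|g|$ is integrable on the cube, and $0<\fJ_n<\infty$.

Summation over the first row shows that
\begin{equation}\label{eq:gauss}
q^{-n^2}\sum_{A\bmod q}e(a\per A/q)=\varrho(q)\qquad\text{if }(a,q)=1.
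\end{equation}
Hence $\fS_n(t)$ is the absolutely convergent product of the local densities
$$\lim_{k\to\infty}p^{k-kn^2}\,\#\{A\bmod p^k:\per A\equiv t\pmod{p^k}\}.$$
The matrices with $g\not\equiv0\pmod p$ alone contribute $1-\varrho(p)>0$ to this limit. Therefore $\fS_n(t)>0$.

\step2 Fix $0<\lambda<1$ and a smooth function $\omega:\RR^n\to[0,1]$ which is supported in $[-1,1]^n$ and equals $1$ on $[-\lambda,\lambda]^n$. From now on constants may depend on $\omega$. Put $\omega_0=\int\omega$. For a matrix with $n$ columns, let $w$ denote the product of the values of $\omega$ at its rows. Set
$$\Sigma(\theta)=\sum_{A:\ C\in\cC(H)}w(A/H)\,e(\theta\per A),\qquad Z(H)=\int_0^1\Sigma(\theta)e(-t\theta)\,d\theta .$$
Thus $Z(H)$ is the weighted number of solutions with $\det Q(C)\ne0$.

Fix $R$. For large $H$ the major arcs are disjoint. The condition on $C$ removes only $O(H^{n^2-1})$ terms from $\Sigma$. Splitting $A$ into residue classes and using~\eqref{eq:gauss} and Riemann sums, we obtain
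$$\Sigma(a/q+\beta H^{-n})=H^{n^2}\bigl(\varrho(q)\mathcal I(\beta)+o(1)\bigr),\qquad\mathcal I(\beta)=\int w(A)e(\beta\per A)\,dA,$$
uniformly for $q\le R$, $(a,q)=1$ and $|\beta|\le R$. With $\check\omega(\xi)=\int\omega(x)e(x\cdot\xi)\,dx$ we have $\mathcal I(\beta)=\int w(B)\check\omega(\beta g(B))\,dB$. By Step 1 this is integrable in $\beta$, and Fourier inversion gives
$$\int_\RR\mathcal I(\beta)\,d\beta=\fJ(\omega):=\int\frac{w(B)}{\|g(B)\|}\Bigl(\int_{g(B)^\perp}\omega\Bigr)dB .$$
Consequently
\begin{equation}\label{eq:major}
\lim_{R\to\infty}\lim_{H\to\infty}H^{-D}\int_{\mathfrak M(R)}\Sigma(\theta)e(-t\theta)\,d\theta=\fS_n(t)\fJ(\omega).
\end{equation}

\step3 Put $f(\xi,y)=\check\omega(\xi)\omega(y)$. By~\eqref{eq:laplace} and Poisson summation in $x$,
$$\Sigma(\theta)=H^n\sum_{C\in\cC(H)}w(C/H)\,\tilde f(\cL(\theta,C)).$$
Since $\omega(0)=1$, formula~\eqref{eq:siegel} gives $\int\tilde f\,d\mu_G=2\omega_0$.

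As $f$ is a Schwartz function, $|\tilde f(\cL)|$ is at most a constant times the number of vectors in $\cL$ of norm at most $1/(2n)$. The symplectic product of two such vectors is an integer of absolute value less than $1$. So they span an isotropic subspace, which has dimension at most $n$. Lemma~\ref{lem:packing} gives $|\tilde f|\ll K^n(1+\nu_K)$. Choose a continuous compactly supported function $\chi_K:G/\Gamma\to[0,1]$ equal to $1$ on $\{\nu_K=0\}$. Then
$$|(1-\chi_K)\tilde f|\ll K^n\nu_K .$$
Apply Lemma~\ref{lem:cusp} to this part and Lemma~\ref{lem:equi} to $\varphi=\chi_K\tilde f$. The function $\varphi$ is bounded, so its integral over $\mathfrak M(R)$ is $o(1)$. We obtain
\begin{multline*}
H^{-D}\int_{\mathfrak m(R)}\Sigma(\theta)e(-t\theta)\,d\theta\\
=\delta_t\,\omega_0^{n-2}\int\chi_K\tilde f\,d\mu_G+O(K^{-1/2}+K^nR^{-\eta})+o(1).
\end{multline*}
Let first $H$, then $R$, and then $K$ tend to infinity. By~\eqref{eq:major} and dominated convergence,
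\begin{equation}\label{eq:Z}
\lim_{H\to\infty}H^{-D}Z(H)=\fS_n(t)\fJ(\omega)+2\delta_t\,\omega_0^{n-1}.
\end{equation}

\step4 A matrix counted by $Z(H)$ has a zero line if and only if $x=0$ or $y=0$. These matrices account for exactly the last term in~\eqref{eq:Z}. By Lemma~\ref{lem:singular}, the sum of $w(A/H)$ over all solutions without a zero line is therefore $(\fS_n(t)\fJ(\omega)+o(1))H^D$. This sum lies between $P_n^*(t;\lambda H)$ and $P_n^*(t;H)$. By homogeneity, $\lambda^D\fJ_n\le\fJ(\omega)\le\fJ_n$. Letting $\lambda\to1$ completes the proof.
\end{proof}

\section{Applications}

We first compare the permanent with the determinant by the counting argument of~\cite{DGKO}.

\begin{proof}[Proof of Corollary~\ref{cor:polya}]
Suppose that $\Phi$ exists. Every singular matrix in $M_n(H)$ is then the image of a matrix of norm at most $cH$ with permanent zero. By Theorem~\ref{thm:main} there are $O_c(H^D)$ such matrices. But $M_n(H)$ contains $\gg H^D\log H$ singular matrices by~\cite{Kat}, a contradiction.
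\end{proof}

Next we count rational points. The height of a rational point of $\mathbb P^{n^2-1}$ is the norm of a primitive integer matrix representing it.

\begin{corollary}
Let $n\ge3$, and remove from the hypersurface $\per A=0$ in $\mathbb P^{n^2-1}$ the $2n$ linear spaces given by a zero line. The number of remaining rational points of height at most $H$ is asymptotic to
$$\frac{\fS_n(0)\fJ_n}{2\zeta(n^2-n)}\,H^{n^2-n}.$$
\end{corollary}

\begin{proof}
The number equals $\frac12\sum_{k\le H}\mu(k)P_n^*(0;H/k)$, where $\mu$ is the M\"obius function. Apply Theorem~\ref{thm:main} and dominated convergence.
\end{proof}

\section{Examples and Remarks}

\begin{example}
For $t=1$ the inner sum in $\fS_n(t)$ is $\mu(q)$, so $\fS_n(1)=\prod_p(1-\varrho(p))$. The proportion of matrices modulo $p$ with nonzero permanent is $(1-1/p)(1-\varrho(p))$. For $n=3$ and odd $p$ there are $p^2(p-1)^5$ more such matrices than invertible ones, by~\cite[Lemma~3.1]{DGKO}. For $p=2$ the two sets coincide. Hence
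$$P_3(1;H)\sim\frac{21}{32}\prod_{p>2}\Bigl(1-\frac5{p^3}+\frac6{p^4}-\frac3{p^5}+\frac1{p^6}\Bigr)\,\fJ_3\,H^6 .$$
\end{example}

\begin{example}
The hypothesis $n\ge3$ is necessary. For $n=2$, changing the sign of one entry turns the permanent into the determinant. So $P_2(0;H)$ has order $H^2\log H$, and Corollary~\ref{cor:polya} fails.
\end{example}

\begin{example}
The condition on norms in Corollary~\ref{cor:polya} cannot be dropped. For each $t$, the sets of integer matrices with permanent $t$ and with determinant $t$ are both countably infinite. Matching them for every $t$ gives a bijection $\Phi$ with $\per A=\det\Phi(A)$, as in the construction of~\cite{DGKO} for infinite fields.
\end{example}

\begin{remark}
The proof of Lemma~\ref{lem:upper}, and hence the solution of Problem~\ref{pr:order}, uses no ergodic theory. The asymptotic formula does use Theorem~\ref{thm:MS}, and for this reason we obtain no rate for the error term.
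\end{remark}

\end{document}
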